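\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\x}{\mathtt x}
\newcommand{\z}{\mathtt z}
\newcommand{\e}{\mathtt e}
\newcommand{\M}{\mathcal M}
\newcommand{\per}{\operatorname{per}}

\begin{document}

\title[Prescribing the ends]{Prescribing the ends of solutions to the Allen-Cahn equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the possible directions of the ends of an entire solution of $\Delta u-F'(u)=0$ in the plane, where $F$ is any even double well potential. Given $k\geq 2$ lines through the origin, we prove that there is a $2k$-ended solution whose ends are exactly parallel to these lines. This holds for all choices of the lines when $k\leq 4$. For $k\geq5$ it holds outside a closed set of measure zero which does not depend on $F$. We also prove that, for every $F$ and every $k\geq 3$, an open set of balanced configurations of $2k$ directions is not realized by any solution. This follows from a constraint on the singularities of limit interfaces, which shows that a triple junction, whatever its multiplicities, is never a limit of solutions in a planar domain. No bound on the Morse index is assumed.
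\end{abstract}

\maketitle

\section{Introduction}

This paper deals with solutions of the Allen-Cahn equation
\begin{equation}\label{AC}
\Delta u-F'(u)=0
\end{equation}
in $\R^2$. The potential $F$ is smooth and even, and it satisfies
\[
F(1)=F'(1)=0,\qquad F''(1)>0,\qquad F'<0\ \mbox{ in }(0,1).
\]
The standard example is $F(u)=\frac14(1-u^2)^2$. All our solutions take their values in $(-1,1)$. We may therefore modify $F$ outside $[-1,1]$, and we assume that $F''$ has a positive lower bound on $[1,\infty)$.

Let $H$ be the odd, increasing solution of $H''=F'(H)$ with $H(\pm\infty)=\pm1$. Composing $H$ with the signed distance to a line gives a \emph{heteroclinic solution} of (\ref{AC}). The next simplest solutions look like heteroclinic solutions along $2k$ half lines, called their \emph{ends}. These are exactly the solutions of finite Morse index \cite{KLP,WW}.

A first question in their classification is which directions $\e_1,\dots,\e_{2k}\in S^1$ the ends can have. The balancing condition
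\begin{equation}\label{bal}
\e_1+\dots+\e_{2k}=0
\end{equation}
is necessary \cite{Gui,dPKP}. For $k=2$ it says that the ends are parallel to two lines, and M. Kowalczyk, Y. Liu and F. Pacard \cite{KLP} proved that every pair of distinct lines through the origin occurs.

Our main result extends their theorem to any number of lines, with a genericity condition when there are five or more. We also show that, as soon as $k\geq3$, there is no potential for which (\ref{bal}) is sufficient.

\section{The space of $2k$-ended solutions}

Let $\theta_1<\dots<\theta_{2k}<\theta_1+2\pi$ and $r_1,\dots,r_{2k}\in\R$. We set $\e_j:=(\cos\theta_j,\sin\theta_j)$, write $\perp$ for the rotation by $\pi/2$, and define
\[
\Omega_j:=\{\x\in\R^2\,:\,\x\cdot\e_j>\x\cdot\e_i\ \mbox{ for all } i\neq j\}.
\]
The following definition is equivalent to the one of \cite{dPKP,KLP}.

\begin{definition}
An entire solution $u$ belongs to $\M_{2k}$, with ends $r_j\e_j^\perp+\R\,\e_j$, if
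\[
u-(-1)^jH(\x\cdot\e_j^\perp-r_j)\in W^{2,2}(\Omega_j),\qquad j=1,\dots,2k.
\]
It belongs to $\M_{2k}^{sym}$ if, in addition, $u(-\x)=(-1)^ku(\x)$.
\end{definition}

The choice of the angles $\theta_j$ is regarded as part of the data. If $u\in\M^{sym}_{2k}$, then $\theta_{j+k}=\theta_j+\pi$ and $r_{j+k}=r_j$. The zero set of $u(\cdot/\varepsilon)$ then converges, as $\varepsilon\to0$, to the union of the $k$ lines $\R\,\e_j$. As in \cite{KLP}, we introduce the \emph{classifying map}
\[
\mathcal P:\M_{2k}^{sym}\to\mathcal A_k:=\{\theta\in\R^k\,:\,\theta_1<\dots<\theta_k<\theta_1+\pi\},\qquad u\mapsto(\theta_1,\dots,\theta_k).
\]

Let us recall what is known for $k\geq3$. Solutions with equal angles are obtained by reflection \cite{ACM}. Solutions with almost parallel ends are constructed in \cite{dPKPW}. In \cite{KLPW}, $4$-ended solutions are glued along a large dilation of a generic arrangement of lines. The last two constructions are perturbative, and they determine the directions of the ends up to a small error. For the sine-Gordon potential, Y. Liu and J. Wei \cite{LW} have classified all solutions with finitely many ends by means of complete integrability. In that case the ends always come in opposite pairs.

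Our first result is a compactness theorem.

\begin{theorem}[Properness]\label{th:proper}
For each $k\geq2$ there is a relatively closed set $E_k\subset\mathcal A_k$, independent of $F$, with the following properties.
\begin{itemize}
\item[(i)] $E_k$ is empty for $k\leq4$.
\item[(ii)] If $\theta\in E_k$, the numbers $\cos(\theta_j-\theta_1)$, $j=2,\dots,k$, are algebraically dependent over $\mathbb Q$. In particular, $E_k$ has measure zero.
\item[(iii)] If $u_n\in\M^{sym}_{2k}$ and $\mathcal P(u_n)\to\theta\in\mathcal A_k\setminus E_k$, then a subsequence converges, together with its ends, to an element of $\mathcal P^{-1}(\theta)$.
\end{itemize}
\end{theorem}

The convergence in (iii) is smooth on compact sets, with a uniform exponential estimate at infinity. It leads to our main result.

\begin{theorem}[Surjectivity of $\mathcal P$]\label{th:onto}
For every $F$, every $k\geq2$ and every $\theta\in\mathcal A_k\setminus E_k$, there exists $u\in\M_{2k}^{sym}$ whose ends have the directions $\pm\e_1,\dots,\pm\e_k$.
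\end{theorem}

Thus any two, three or four lines can be prescribed, and so can an open dense set of configurations of full measure for every $k$. For example, by the Lindemann-Weierstrass theorem, it is enough that the angles $\theta_j-\theta_1$ be algebraic numbers which are linearly independent over $\mathbb Q$. By \cite{LW}, a theorem valid for all potentials can only concern opposite pairs of directions. In this sense Theorem~\ref{th:onto} is optimal, except for the set $E_k$. We do not know whether its conclusion holds on $E_k$ when $k\geq5$.

\medskip

We turn to obstructions. Let $\varepsilon_n\to0$, and let $u_n$ solve $\varepsilon_n^2\Delta u_n=F'(u_n)$ in an open subset of $\R^2$. Assume that the measures
\[
\Big(\frac{\varepsilon_n}2|\nabla u_n|^2+\frac1{\varepsilon_n}F(u_n)\Big)\,d\x
\]
have bounded mass, and set $\sigma:=\int_\R (H')^2$. By J. Hutchinson and Y. Tonegawa \cite{HT}, a subsequence converges to $\sigma$ times the weight of a stationary integral $1$-varifold, each of the two terms contributing one half. By W. Allard and F. Almgren \cite{AA}, such a varifold is a locally finite union of segments with integer multiplicities. We call it a \emph{limit interface}. Its \emph{vertices} are the points near which it is not a single segment.

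\begin{theorem}[Junctions]\label{th:junction}
At a vertex of a limit interface, any two consecutive angles add up to at most $\pi$. In particular, there is no triple junction, whatever the multiplicities, and a vertex with exactly four directions is the crossing of two lines.
\end{theorem}

A triple junction of multiplicity one is excluded because there are only two phases, but this says nothing about, for instance, a doubled triple junction. Earlier restrictions on the vertices assume stability \cite{Ton}, Morse index one \cite{Man}, or the sine-Gordon potential and bounded Morse index \cite{CM}. Theorem~\ref{th:junction} has the following counterpart for entire solutions.

\begin{theorem}\label{th:non}
For every $F$ and every $k\geq3$, a nonempty open subset of the set of configurations of $2k$ distinct directions satisfying (\ref{bal}) is not realized by any element of $\M_{2k}$.
\end{theorem}

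The paper is organized as follows. In section 3 we attach a convex function to each solution. In section 4 we show that, at large scales, these functions converge to piecewise affine functions, which we call limit nets. Section 5 gives uniform estimates along the ends. Theorems~\ref{th:junction} and \ref{th:non} are proved in section 6. In section 7 we show that a loss of compactness produces a net which exists only for exceptional directions, whatever the potential. This allows us, in section 8, to deform $F$ into the sine-Gordon potential and to conclude by a degree argument.

\medskip

The study of $\M_{2k}$ has been guided by the analogy with singly periodic minimal surfaces with $2k$ Scherk ends. These exist for every strictly convex equilateral $2k$-gon, that is, whenever the directions are distinct and (\ref{bal}) holds \cite{Kar,PT}. The same polygon will appear below as the image of a gradient map. Theorem~\ref{th:onto} recovers the existence statement for almost all centrally symmetric polygons, and Theorem~\ref{th:non} shows that it fails for general ones.

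\section{Two tools}

Let $F_0(u):=(1+\cos\pi u)/\pi^2$ on $[-1,1]$, extended to $\R$ as in the introduction, and let
\[
F_\tau:=(1-\tau)F_0+\tau F,\qquad \tau\in[0,1].
\]
Each $F_\tau$ satisfies our assumptions. From now on, a solution may have any of these potentials, and all constants are uniform in $\tau$. Along a sequence of solutions we allow the parameter to vary, and we assume that it converges. We write $F,H,\sigma$ for $F_\tau,H_\tau,\sigma_\tau$ when no confusion can arise.

\subsection{Decay away from the zero set}

The following estimate is a local form of \cite[Lemma 4.2]{KLP}.

\begin{lemma}\label{le:decay}
There is $\alpha>0$ with the following property. Let $u$ be a solution with no zero in $B_R(\x)$, $R\geq1$. Assume that $\int_BF(u)\leq\Lambda\rho$ for every disc $B\subset B_R(\x)$ of radius $\rho$. Then
\[
1-|u(\x)|+|\nabla u(\x)|\leq C(\Lambda)\,e^{-\alpha R}.
\]
\end{lemma}

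\begin{proof}
We may assume that $u>0$. A limit of such solutions, centered at $\x$, with $R\to\infty$, is bounded and superharmonic in $\R^2$. Hence it equals $0$ or $1$, and the energy bound excludes $0$. So $u$ is as close to $1$ as we wish in $B_{R-R_0}(\x)$, for some $R_0$ depending on $\Lambda$. There we have $\Delta(1-u)\geq4\alpha^2(1-u)$, where $\alpha$ only depends on $\min_\tau F_\tau''(1)$. We conclude by comparison with a translate of $\cosh(\sqrt2\alpha x)\cosh(\sqrt2\alpha y)$ and by interior estimates.
\end{proof}

\subsection{The convex function of a solution}

Let $u$ be a solution in a disc or in the plane, and let $\xi:=F(u)-\frac12|\nabla u|^2$. The equation gives
\[
\partial_y(u_x^2+\xi)=\partial_x(u_xu_y),\qquad \partial_x(u_y^2+\xi)=\partial_y(u_xu_y).
\]
Hence there is a function $U$, unique up to an affine function, such that
\begin{equation}\label{eq:U}
D^2U=\nabla u\otimes\nabla u+\xi\,I,\qquad \Delta U=2F(u).
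\end{equation}
If $u$ is entire, then $\xi\geq0$ by Modica's inequality \cite{Mod}, so $U$ is convex. This function integrates the balancing formul\ae\ of \cite{Gui,dPKP}. It has been used by P. Smyrnelis \cite{Smy} and K. Wang \cite{Wang}.

We shall need a few elementary facts about a convex function $W$. The ratio
\[
\Theta_W(\x,R):=\frac1{2\sigma R}\int_{B_R(\x)}\Delta W
\]
is $\pi/\sigma$ times the mean radial derivative of $W$ on $\partial B_R(\x)$, so it is nondecreasing in $R$. If $W$ is defined in $\R^2$ and this ratio is bounded, then $W$ is Lipschitz. The closure $P=P(W)$ of the set of its subgradients is then compact and convex. Writing $h_P(\x):=\max_{a\in P}a\cdot\x$, we have
\[
W\leq W(0)+h_P,\qquad \lim_{R\to\infty}W(R\,\x)/R=h_P(\x).
\]
Cauchy's formula for the perimeter gives
\begin{equation}\label{eq:per}
\Theta_W(\x,0^+)=\frac{\per\partial W(\x)}{2\sigma},\qquad
\Theta_W(\x,\infty)=\frac{\per P(W)}{2\sigma}.
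\end{equation}
Here $\partial W(\x)$ is the subdifferential, and the perimeter of a segment is twice its length. Two nested compact convex sets with the same perimeter coincide. Finally, if $W_n\to W$ and $\x_n\to\x$, then $D^2W_n\to D^2W$ as measures, and limits of subgradients of $W_n$ at $\x_n$ belong to $\partial W(\x)$.

\section{Limit nets}

To treat entire and local solutions together, we allow a small error in Modica's inequality.

\begin{definition}\label{de:net}
Let $u_n$ be solutions in $B_{R_n}$, with $R_n\to\infty$. Assume that there are uniformly Lipschitz convex functions $U_n$ and numbers $\eta_n\geq0$ such that
\[
D^2U_n=\nabla u_n\otimes\nabla u_n+(\xi_n+\eta_n)I,\qquad \eta_nR_n\to0.
\]
A \emph{limit net} is a locally uniform limit
\[
W(\x)=\lim_{n\to\infty}\frac{U_n(\rho_n\x)-U_n(0)}{\rho_n},\qquad\mbox{where}\quad \rho_n\to\infty,\quad\rho_n/R_n\to0.
\]
\end{definition}

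For entire solutions we take $\eta_n=0$, and $R_n$ as large as needed. We may always move the origin by $o(R_n)$. By a diagonal argument, if $W$ is a limit net, then so are its blow-down $h_{P(W)}$ and its blow-ups $h_{\partial W(\x)}$.

\begin{proposition}\label{pr:net}
A limit net $W$ is the maximum of finitely many affine functions. Across each edge, $\nabla W$ jumps by $m\sigma$ times a unit normal, where the \emph{multiplicity} $m$ is a positive integer. The \emph{degree} of each vertex, that is, the sum of the multiplicities of its edges, is even. Moreover, $\per P(W)$ is an integer multiple of $2\sigma$.
\end{proposition}

The edges at a vertex $q$ point along the outer normals of the polygon $\partial W(q)$, and the lengths of its sides are $\sigma$ times their multiplicities. In particular these directions, counted with multiplicity, add up to zero. The unbounded edges are related to $P(W)$ in the same way.

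The integrality is the theorem of \cite{HT}. Since our potentials vary, and since convexity makes the argument short, we include a proof.

\begin{proof}
{\bf Step 1}. We work in $B_{R_n/2}$, where $\nabla u_n$ is bounded. We have $\Theta_{U_n}\leq C$. Since $\Delta U_n\geq2F(u_n)$, monotonicity gives
\begin{equation}\label{eq:low}
\Theta_{U_n}(\z,R)\geq c>0\qquad\mbox{if } u_n(\z)=0 \mbox{ and } R\geq1 .
\end{equation}
Together with Lemma~\ref{le:decay}, this shows that the rescaled zero sets converge to the support of $\Delta W$, and that $\Theta_W\geq c$ on this support.

Let $d_n$ be the distance to the union of $\{u_n=0\}$ and $\partial B_{R_n}$, so that $F(u_n)\leq Ce^{-\alpha d_n}$. For $1\leq R\leq R_n/8$, the two bounds on $\Theta_{U_n}$ show that the zeros in $B_{2R}$ are covered by $CR$ unit discs. Hence
\begin{equation}\label{eq:d}
\int_{B_R}e^{-\alpha d_n/2}\leq CR.
\end{equation}
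Also, $\int(\xi_n+\eta_n)^2\leq\int\det D^2U_n\leq C$, since the last integral is the area of the image of $\nabla U_n$. Splitting $B_R$ according to whether $d_n\leq L$ or not, we get
\[
0\leq\int_{B_R}(\xi_n+\eta_n)\leq Ce^{\alpha L/4}\sqrt R+Ce^{-\alpha L/2}R+\pi\eta_nR^2 .
\]
As $L$ is arbitrary, the term $(\xi_n+\eta_n)I$ disappears in the limit at scale $\rho_n$.

Consider the varifolds with weight $\sigma^{-1}|\nabla u_n|^2d\x$ and tangent direction $\nabla u_n^\perp$. After rescaling, a subsequence converges to a varifold $V$ with weight $\sigma^{-1}\Delta W$. Its first variation along a vector field $X$ is
\[
\sigma^{-1}\int(\Delta W\,I-D^2W):DX=0.
\]
Since its density is bounded below, $V$ is rectifiable \cite{All}.

\medskip

{\bf Step 2}. Assume that $W-\frac12m\sigma|y|$ is affine in $(-3,3)^2$, for some real $m>0$. We claim that $m$ is an integer, and that $u_n(0,\rho_n)\,u_n(0,-\rho_n)$ has the sign of $(-1)^m$ for large $n$.

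In $Q_n:=(-2\rho_n,2\rho_n)^2$, the zeros of $u_n$ satisfy $y=o(\rho_n)$, and $\int_{Q_n}\partial_x^2U_n=o(\rho_n)$. By averaging and (\ref{eq:d}), there are $x_n\in(-\rho_n,\rho_n)$ such that
\[
\int_{Q_n}e^{-|x-x_n|}\,\partial_x^2U_n\to0,\qquad\int_{-\rho_n}^{\rho_n}e^{-\alpha d_n(x_n,y)/2}\,dy\leq C.
\]
Suppose that $|y_n|\leq\rho_n$ and that $d_n(x_n,y_n)$ is bounded. Any limit of the $u_n$, centered at $(x_n,y_n)$, has a zero and satisfies $u_x=0$ and $\xi=0$. It is therefore of the form $\pm H(y-y_0)$.

It follows that the zeros of $u_n(x_n,\cdot)$ in $[-\rho_n,\rho_n]$ are simple and increasingly far apart. For fixed $L$ and large $n$, the intervals of radius $L+1$ around them cover the set where $d_n\leq L$. Each interval contributes $\sigma+O(e^{-\alpha L})+o(1)$ to
\[
\int_{-\rho_n}^{\rho_n}\partial_y^2U_n(x_n,y)\,dy=m\sigma+o(1).
\]
The rest of the segment contributes at most $Ce^{-\alpha L/2}+4\eta_n\rho_n$. So the number of zeros is eventually equal to $m$, which proves the claim.

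\medskip

{\bf Step 3}. We apply Step 2 to the blow-ups of $W$ at the points where $V$ has a tangent line. This shows that $V$ is integral. By \cite{AA}, it is a locally finite union of segments, and $W$ is affine on each complementary region. The sign rule of Step 2, applied to the edges around a vertex, shows that the degree is even. Applying all this to $h_P$, where $P=P(W)$, we find that $P$ is a possibly degenerate polygon, with sides in $\sigma\mathbb N$ and perimeter in $2\sigma\mathbb N$.

\medskip

{\bf Step 4}. It remains to examine $W$ at infinity. By the lower density bound, outside a large disc the edges lie in thin cones around the outer normals of $P$. Between two such cones $W$ is affine, and its gradient is a vertex of $P$.

Let $\e$ be the outer normal of a side of length $m\sigma$, and let $t:=\x\cdot\e$. In the cone around $\e$, the mass of $V$ between $t=R$ and $t=2R$ is $(m+o(1))R$. So some cross section $t=t_0$, containing no vertex, meets edges of total multiplicity at most $m$. Since $\nabla W$ changes by $m\sigma\e^\perp$ along this section, all these edges are parallel to $\e$.

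Hence $\partial_tW$ takes its largest possible value $h_P(\e)$ on the section, as it does on the sides of the cone. By convexity, it keeps this value in the part $t\geq t_0$ of the cone. The edges there are thus finitely many parallel half lines.
\end{proof}

\section{The behavior along the ends}

We say that an entire solution has \emph{linear growth} if $\int_{B_R}F(u)\leq CR$. We then write $P(u):=P(U)$, a set which is defined up to translation. Elements of $\M_{2k}$ have linear growth.

In \cite{Wang}, the function $U$ is used to prove that the blow-down of such a solution is unique, and multiplicity one is obtained when the Morse index is finite. Exponential asymptotics in $\M_{2k}$ are proved in \cite{dPKP}. We need a version of these results which is uniform and does not involve the index.

\begin{proposition}\label{pr:ends}
{\rm (i)} A solution $u$ with linear growth belongs to $\M_{2k}$ for some $k\geq1$. The sides of $P(u)$ are $\sigma\e_1^\perp,\dots,\sigma\e_{2k}^\perp$, and
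\begin{equation}\label{eq:exp}
\big|\nabla^l\big(u-(-1)^jH(\x\cdot\e_j^\perp-r_j)\big)\big|\leq Ce^{-\delta_0|\x|}\quad\mbox{in }\Omega_j,\qquad l=0,1,2.
\end{equation}
Here $\delta_0>0$ only depends on a lower bound for the angles between the ends.

{\rm (ii)} Let $u_n$ and $u$ have linear growth. Assume that $(u_n,U_n)\to(u,U)$ on compact sets and that $P(u_n)\to P(u)$. Then the ends of $u_n$ converge to those of $u$, and (\ref{eq:exp}) holds for $u_n$, uniformly for large $n$.
\end{proposition}

\begin{proof}
We run the same argument twice, first for the constant sequence $u_n=u$ and then for the sequence in (ii).

By Proposition~\ref{pr:net}, $P_n:=P(u_n)$ is a polygon or a segment, with outer normals $\e_j$ and sides $m_j\sigma\e_j^\perp$. In case (ii) we already know that all $m_j$ equal $1$. So, for large $n$, $P_n$ and $P:=P(u)$ have the same number of vertices, and the vertices converge. We normalize $U_n(0)=0$. We denote by $S_j$ the open sector between $\e_j$ and $\e_{j+1}$, omitting the index $n$. All the estimates below are uniform for large $n$.

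\medskip

{\bf Step 1}. For any $\rho_n\to\infty$ and any fixed $R$, convexity gives, for large $n$,
\[
U_n(R\,\x)/R\leq U_n(\rho_n\x)/\rho_n\leq h_{P_n}(\x).
\]
So every limit net of the sequence is $h_P$. By (\ref{eq:low}), outside a large disc the zeros of $u_n$ lie in arbitrarily thin cones around the rays $\R^+\e_j$.

By Lemma~\ref{le:decay}, $D^2U_n$ decays exponentially in each closed subsector of $S_j$. Hence there is an affine function $A_j$, with bounded coefficients, such that $U_n-A_j$ and its gradient decay exponentially in these subsectors. The linear part of $A_j$ coincides with $h_{P_n}$ in $S_j$. Since $A_j$ is a limit of tangent planes, $U_n\geq A_j$. Since also $U_n\leq h_{P_n}$, we get
\[
0\leq U_n-A_j\leq C\qquad\mbox{in all of } S_j .
\]
If $B_D(\z)\subset S_j$, this gives $\Theta_{U_n}(\z,D/2)\leq C/D$. By (\ref{eq:low}), the zeros of $u_n$ lie within a bounded distance of the rays.

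\medskip

{\bf Step 2}. Fix $j$. We define $r_j$ and the coordinates $(t,s)$ by
\[
t=\x\cdot\e_j,\qquad s=\x\cdot\e_j^\perp-r_j,\qquad A_j-A_{j-1}=m_j\sigma s .
\]
We work in a thin cone $|s|\leq\kappa t$, with $t$ large. There $|D^2U_n|\leq Ce^{-\alpha|s|}$. Integrating in $s$ from the sides of the cone, we obtain
\begin{equation}\label{eq:two}
|U_n-A_{j-1}-m_j\sigma s_+|\leq Ce^{-\alpha|s|}+Ce^{-ct},\qquad
\int_{|s|\leq\kappa t}s\,\partial_s^2U_n\,ds=O(e^{-ct}).
\end{equation}
Center $(u_n,U_n-A_{j-1})$ at points $(t_n,0)$ with $t_n\to\infty$, and let $(\bar u,\bar U)$ be a limit. Then $\bar U-m_j\sigma s_+=O(e^{-\alpha|s|})$.

Being convex and bounded on each line $s=const$, the function $\bar U$ does not depend on $t$. By (\ref{eq:U}), $\bar u_t^2+\bar\xi=0$, so $\bar u=\pm H(s-s_0)$ and $\partial_s^2\bar U=H'(s-s_0)^2$. This forces $m_j=1$ and, since $H'$ is even, $s_0=0$.

Thus $u_n$ is uniformly close to $\pm H(s)$ for large $t$. The sign does not depend on $t$, by continuity, and it alternates with $j$.

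\medskip

{\bf Step 3}. Let $v:=\chi(s/t)\,(\pm u_n-H(s))$, where $\chi$ is supported in $(-\kappa,\kappa)$ and equals $1$ near $0$. Then $|v|+|\nabla v|$ is bounded by $Ce^{-\alpha|s|}$ and tends to $0$ as $t\to\infty$. Moreover,
\[
\Delta v-F''(H)v=O(v^2)+O(e^{-ct}).
\]
By (\ref{eq:U}),
\[
\partial_s^2U_n=(H')^2+\partial_s(H'v)+O(v^2+|\nabla v|^2)+O(e^{-ct}).
\]
The second formula in (\ref{eq:two}) and the Cauchy-Schwarz inequality then give
\[
\Big|\int H'v\,ds\Big|\leq C\int|s|(v^2+|\nabla v|^2)\,ds+Ce^{-ct}
\leq o(1)\Big(\int(v^2+|\nabla v|^2)\,ds\Big)^{1/2}+Ce^{-ct}.
\]
The operator $\ell:=-\partial_s^2+F''(H)$ has kernel $\R H'$, and the rest of its spectrum lies in $[\nu,\infty)$ for some $\nu>0$. Hence, for large $t$, the function $g(t):=\int v^2\,ds$ satisfies
\[
\tfrac12g''=\int\big(v_t^2+v_s^2+F''(H)v^2\big)\,ds+o(1)\,g+O(e^{-ct})\geq c\,g-Ce^{-ct}.
\]
Since $g$ is bounded, it decays exponentially by the maximum principle. Elliptic estimates give (\ref{eq:exp}) near the rays, and Lemma~\ref{le:decay} gives it elsewhere. All the rates only depend on $\alpha$, on $\ell$ and on the angles. The convergence of the ends follows from the uniform estimate.
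\end{proof}

\section{The junctions of a limit interface}

The obstruction comes from an elementary inequality, which is a strict form of the first problem of the 1973 International Mathematical Olympiad. Parity plays a related role for equilateral polygons in \cite{PT}.

\begin{lemma}\label{le:odd}
The sum of an odd number $N\geq3$ of unit vectors lying in an open half plane has norm larger than $1$.
\end{lemma}

\begin{proof}
Order the vectors $v_1,\dots,v_N$ by their angles, and let $v$ be the middle one. For $i<N/2$, the vector $v$ lies between $v_i$ and $v_{N+1-i}$, which make an angle less than $\pi$. Hence $(v_i+v_{N+1-i})\cdot v>0$, and $\sum_i v_i\cdot v>1$.
\end{proof}

To apply this to an edge of higher multiplicity, we look at the vertex at a smaller scale.

\begin{lemma}\label{le:zoom}
Let $q$ be a vertex of a limit net $W$, and let $K:=\partial W(q)$. Then either $K=P(u)$ for a solution $u$ with linear growth, or $K=P(W')$ for a limit net $W'$ all of whose vertices have smaller degree than $q$.
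\end{lemma}

\begin{proof}
We may assume that $W=h_K$ and $q=0$. Let $2m$ be the degree of $q$, and let $U_n,\rho_n$ be as in Definition~\ref{de:net}. Let $\rho_n'$ be the smallest radius such that
\[
\Theta_{U_n}(\x_n,\rho'_n)=m-\tfrac12\qquad\mbox{for some }|\x_n|\leq\rho_n .
\]
For every $\delta>0$ we have $\Theta_{U_n}(0,\delta\rho_n)\to m$, so $\rho'_n=o(\rho_n)$. By monotonicity, any limit $\x$ of $\x_n/\rho_n$ satisfies $\Theta_W(\x,0^+)\geq m-\frac12$. Each side of $K$ is shorter than half the perimeter, so the edges of $W$ have multiplicity at most $m-1$. Hence $\x=0$. Consequently, limits of $\nabla U_n$ at points $\x_n+o(\rho_n)$ belong to $K$.

If a subsequence of $\rho'_n$ is bounded, then $u_n(\x_n+\cdot)$ subconverges to an entire solution $u$ with $P(u)\subset K$ and $\per P(u)\geq2\sigma(m-\frac12)$. This perimeter is a multiple of $2\sigma$, so $P(u)=K$.

If $\rho_n'\to\infty$, we take a limit net $W'$ with centers $\x_n$ and scales $\rho_n'$. The same argument gives $P(W')=K$. The minimality of $\rho'_n$ gives $\Theta_{W'}(\cdot,0^+)\leq m-\frac12$ everywhere.
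\end{proof}

\begin{proposition}\label{pr:half}
At a vertex of a limit net, every closed half plane $\{v\,:\,v\cdot\mathtt n\geq0\}$ contains at least two distinct directions of edges.
\end{proposition}

\begin{proof}
Assume that this fails at a vertex $q$, of least possible degree among all limit nets, and let $K$ be the subdifferential at $q$. Since $K$ has interior points, one of its outer normals $\e$ satisfies $\e\cdot\mathtt n>0$. By assumption, all the others satisfy $v\cdot\mathtt n<0$. These conditions on $\mathtt n$ are open. We apply Lemma~\ref{le:zoom}.

Suppose that $K=P(u)$. By Proposition~\ref{pr:ends}, $K$ has an even number of sides, at least four, all of length $\sigma$. The normals other than $\e$ add up to $-\e$, which contradicts Lemma~\ref{le:odd}.

So $K=P(W')$. The net $W'$ has a vertex, since otherwise its edges would be parallel lines and $K$ would be a segment. After a small change of $\mathtt n$, a unique vertex $q'$ maximizes $\x\cdot\mathtt n$. An edge leaving $q'$ in a direction $v$ with $v\cdot\mathtt n\geq0$ cannot end at another vertex. It is therefore unbounded, so $v$ is an outer normal of $K$, that is, $v=\e$. Thus the statement fails at $q'$, whose degree is smaller than that of $q$.
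\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:junction}]
Place the vertex at the origin. By \cite[Proposition 3.3]{HT}, the function $\frac{\varepsilon_n}{2}|\nabla u_n|^2-\frac1{\varepsilon_n}F(u_n)$ is bounded above on compact sets, uniformly in $n$. Hence $u_n(\varepsilon_n\cdot)$ solves (\ref{AC}) and satisfies $\xi_n+\eta_n\geq0$, with $\eta_n:=C\varepsilon_n$, in a disc of radius $c/\varepsilon_n$.

The corresponding functions $U_n$ are convex and satisfy $\int\Delta U_n\leq C/\varepsilon_n$. After subtraction of affine functions, they are uniformly Lipschitz in the disc of half the radius.

Take $\rho_n:=\delta_n/\varepsilon_n$ and $R_n:=\sqrt{\delta_n}/\varepsilon_n$, where $\delta_n\to0$ slowly enough. We obtain a limit net whose edges form the tangent cone of the limit interface at the origin. If two consecutive angles added up to more than $\pi$, some closed half plane would contain only one direction, against Proposition~\ref{pr:half}.

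Each angle is less than $\pi$, so a vertex cannot have exactly three directions. If it has four, any two consecutive angles add up to exactly $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:non}]
Let $T$ be the triangle with sides $2\sigma$, $(k-1)\sigma$, $(k-1)\sigma$. Bending its sides slightly outwards, we see that $T$ is a limit of strictly convex $2k$-gons with sides of length $\sigma$. These correspond to configurations of distinct directions satisfying (\ref{bal}).

Suppose that $P(u_n)\to T$ with $u_n\in\M_{2k}$. Choosing $\rho_n$ large enough, we obtain $h_T$ as a limit net, which contradicts Proposition~\ref{pr:half}. So no polygon close to $T$ is realized.
\end{proof}

\section{Properness}

For $\theta\in\mathcal A_k$ we set $\e_{j+k}:=-\e_j$. Let $Z_\theta$ be the polygon centered at the origin with sides $\sigma\e_1^\perp,\dots,\sigma\e_{2k}^\perp$.

\begin{definition}
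A limit net $W$ is an \emph{exceptional net} for $\theta$ if
\[
W(-\x)=W(\x),\qquad P(W)=Z_\theta,\qquad W\neq h_{Z_\theta}.
\]
The set $E_k$ is the closure in $\mathcal A_k$ of the set of $\theta$ which admit an exceptional net for some potential.
\end{definition}

Outside a compact set, an exceptional net consists of $2k$ half lines of multiplicity one. They are contained in lines $\x\cdot\e_j^\perp=r_j$, with $r_{j+k}=r_j$. We first prove Theorem~\ref{th:proper}(iii), allowing the potential to vary.

\begin{lemma}\label{le:compact}
Let $u_n\in\M_{2k}^{sym}$ have potentials $F_{\tau_n}$, and assume that $\mathcal P(u_n)\to\theta\in\mathcal A_k\setminus E_k$. Then a subsequence converges on compact sets to some $u\in\M_{2k}^{sym}$, the ends converge, and (\ref{eq:exp}) holds uniformly.
\end{lemma}

\begin{proof}
We choose $U_n$ even, with $U_n(0)=0$, so that $P(u_n)\to Z_\theta$. Let $\rho_n$ satisfy $\Theta_{U_n}(0,\rho_n)=k-\frac12$.

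If a subsequence of $\rho_n$ tends to infinity, we get an even limit net $W$ with
\[
P(W)\subset Z_\theta,\qquad \Theta_W(0,0^+)\leq k-\tfrac12\leq\Theta_W(0,\infty).
\]
By Proposition~\ref{pr:net} and (\ref{eq:per}), $P(W)=Z_\theta$ and $W\neq h_{Z_\theta}$. This is impossible, since $\theta\notin E_k$.

So $\rho_n$ is bounded, and a subsequence of $u_n$ converges to a solution $u$ with $P(u)\subset Z_\theta$ and $\per P(u)\geq 2\sigma(k-\frac12)$. Again $P(u)=Z_\theta$, and Proposition~\ref{pr:ends}(ii) applies.
\end{proof}

Next we show that the size of an exceptional net is controlled by its half lines.

\begin{lemma}\label{le:hull}
Let $\gamma$ be the smallest angle between the directions $\e_1,\dots,\e_{2k}$. Every vertex $q$ of an exceptional net satisfies $|q|\sin(\gamma/2)\leq\max_j|r_j|$. In particular, the $r_j$ are not all zero.
\end{lemma}

\begin{proof}
Let $q\neq0$ be a vertex at maximal distance from the origin. The edges leaving $q$ in a direction $v$ with $v\cdot q\geq0$ are unbounded, and by Proposition~\ref{pr:half} there are at least two of them. One of them, of direction $\e_j$, makes with $q$ an angle in $[\gamma/2,\pi/2]$. Hence $|r_j|=|q\cdot\e_j^\perp|\geq|q|\sin(\gamma/2)$.

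If all $r_j$ vanished, the origin would be the only vertex, and the net would be $h_{Z_\theta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:proper}{\rm(ii)}]
Let $\theta\in E_k$. Take exceptional nets whose directions converge to $\theta$, dilated so that $\max_j|r_j|=1$. By Lemma~\ref{le:hull}, their vertices stay in a fixed disc. By the compactness theorem for stationary integral varifolds \cite{All}, and by \cite{AA}, a subsequence converges to a finite union of segments and of $2k$ half lines with directions $\e_j$. The limit still satisfies $r_{j+k}=r_j$ and $r\neq0$.

We describe this limit by a finite graph $G$, with repeated edges to account for multiplicities, and by the positions $p_v$ of its vertices. The $j$-th half line starts at a vertex $v(j)$. Adjacent vertices are distinct points, and
\begin{equation}\label{eq:graph}
\sum_{w\sim v}\frac{p_w-p_v}{|p_w-p_v|}+\sum_{v(j)=v}\e_j=0\quad\mbox{for all } v,\qquad r_j=p_{v(j)}\cdot\e_j^\perp .
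\end{equation}
Let $\Sigma_G\subset(S^1)^k$ be the set of $(\e_1,\dots,\e_k)$ for which (\ref{eq:graph}) has a solution with $r_{j+k}=r_j$ and $r\neq0$. By the Tarski-Seidenberg theorem, $\Sigma_G$ is semialgebraic and defined over $\mathbb Q$.

We claim that $\Sigma_G$ has empty interior. Otherwise, by semialgebraic selection and generic smoothness \cite{BCR}, we can choose the $p_v$ as smooth functions of $\theta$ on some open set. Differentiate the first equation in (\ref{eq:graph}), take the scalar product with $p_v$, and sum over $v$. An edge with unit direction $\mathtt t$ from $p_v$ to $p_w$ contributes $(p_v-p_w)\cdot d\mathtt t=0$. What remains is
\[
0=\sum_{j=1}^{2k}p_{v(j)}\cdot d\e_j=2\sum_{j=1}^kr_j\,d\theta_j .
\]
Hence $r=0$, a contradiction.

Thus $\Sigma_G$ has measure zero. It is invariant under simultaneous rotation of the $\e_j$, so its image under $\theta\mapsto(\cos(\theta_j-\theta_1))_{j\geq2}$ also has measure zero. This image is semialgebraic over $\mathbb Q$, hence contained in the zero set of a nonzero polynomial with rational coefficients. There are countably many such polynomials, so $E_k$ has measure zero.
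\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:proper}{\rm(i)}]
Call a vertex \emph{straight} if its edges form full lines, counted with multiplicity. Four unit vectors with zero sum form two opposite pairs, so vertices of degree $4$ are straight.

A vertex of degree $6$ with a multiple edge is also straight. Indeed, the first alternative in Lemma~\ref{le:zoom} is excluded by Proposition~\ref{pr:ends}. In the second one, all vertices of $W'$ have degree $4$, so $W'$ is a union of lines and $K$ is centrally symmetric.

Now consider an exceptional net with $k\leq4$. If all its vertices were straight, it would be a symmetric union of $k$ pairwise nonparallel lines. These would pass through the origin, which is excluded.

So the convex hull $\Gamma$ of the vertices which are not straight is nonempty. It is symmetric, and it is not a point, because a vertex at the origin is straight. We prolong the edges through the straight vertices. From a corner $q$ of $\Gamma$ there then issue $n$ half lines, with distinct directions, and $N$ segments contained in $\Gamma$, counted with multiplicity. The number $n+N$ is even and at least $6$, and these $n+N$ directions add up to zero. The directions of the segments lie in an open half plane, so Lemma~\ref{le:odd} gives $n\geq2$. There are at most $8$ half lines in all.

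If $\Gamma$ is not a segment, it is therefore a parallelogram, with $n=2$ and $N\geq4$ at each corner. At a corner of angle at most $\pi/2$, the directions of the segments have a sum of norm at least $4\cos(\pi/4)>2$. This is impossible.

If $\Gamma$ is a segment, then $n\leq4$. The $N$ segments have the same direction, so $N<n$. This leaves only $n=4$ and $N=2$. Then $q$ has degree $6$ and a double edge, so it is straight, a contradiction.
\end{proof}

This last argument stops at $k=5$, since two opposite vertices of degree $6$ joined by a single edge leave exactly ten half lines.

\section{The surjectivity of the classifying map}

In this section $\theta\in\mathcal A_k\setminus E_k$ is fixed. A function is called \emph{symmetric} if $w(-\x)=(-1)^kw(\x)$.

\subsection{The Fredholm setting}

All cutoff functions below are smooth and homogeneous of degree $0$ near infinity. They are chosen compatibly with $\x\mapsto-\x$.

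Let $\chi_1,\dots,\chi_{2k}$ be a partition of unity outside $B_1$, such that $\chi_j=1$ in a cone around $\R^+\e_j$ and $\chi_j$ is supported between the two neighboring rays. For $r\in\R^k$ we set $r_{j+k}:=r_j$ and
\[
t_j:=\x\cdot\e_j,\qquad s_j:=\x\cdot\e_j^\perp-r_j,\qquad u_{\tau,r}:=\sum_{j=1}^{2k}(-1)^j\chi_j\,H_\tau(s_j).
\]
Let $\omega>0$ be smooth, even, and homogeneous of degree $1$ outside $B_1$, with $\omega=t_j$ there in a cone around each ray. Let $X_\delta$ and $Y_\delta$ be the spaces of symmetric functions in $e^{-\delta\omega}W^{2,2}(\R^2)$ and $e^{-\delta\omega}L^2(\R^2)$ respectively.

Outside $B_1$, the function $u_{\tau,r}$ solves the equation in cones around the rays, and it does so up to an exponentially small error elsewhere. Also, $X_\delta\subset L^\infty$ for $\delta\geq0$. Hence, for small $\delta>0$,
\[
\Phi(\tau,r,w):=\Delta(u_{\tau,r}+w)-F_\tau'(u_{\tau,r}+w)
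\]
defines a smooth map from $[0,1]\times\R^k\times X_\delta$ to $Y_\delta$.

The next lemma is a variant of the linear theory of \cite{dPKP}.

\begin{lemma}\label{le:fred}
For small $\delta>0$, independent of $(\tau,r,w)$, the operator $D_{(r,w)}\Phi$ is Fredholm of index $0$.
\end{lemma}

\begin{proof}
Multiplication by a bounded function tending to $0$ at infinity is compact from $X_\delta$ to $Y_\delta$. So it suffices to show that $L:=-\Delta+F''(u_{\tau,r}):X_\delta\to Y_\delta$ is Fredholm of index $-k$.

\medskip

{\bf Step 1}. For $j\geq1$, let $L_j:=-\partial_{t_j}^2+\ell$, where $\ell$ acts in the variable $s_j$. If $0<\delta^2<\nu$, then
\[
|(p+i\delta)^2+\mu|\geq c\,(1+p^2+\mu)\qquad\mbox{for } p\in\R \mbox{ and } \mu\in\{0\}\cup[\nu,\infty).
\]
By Fourier transform, $L_j$ is an isomorphism from $e^{\mp\delta t_j}W^{2,2}$ to $e^{\mp\delta t_j}L^2$. For small $\delta$, the operator $L_0:=-\Delta+F''(1)$ is an isomorphism with the weights $e^{\mp\delta\omega}$.

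For $j\geq1$, take cutoff functions $\zeta_j,\tilde\zeta_j$ supported where $\chi_j=1$ and $\omega=t_j$. We require that $\zeta_j=1$ far out in a smaller cone, and that $\tilde\zeta_j=1$ on the support of $\zeta_j$. Let $\zeta_0:=1-\sum_{j\geq1}\zeta_j$, and let $\tilde\zeta_0$ equal $1$ on its support and vanish far out in thinner cones around the rays.

Then $\sum_j\tilde\zeta_jL_j^{-1}\zeta_j$ and $\sum_j\zeta_jL_j^{-1}\tilde\zeta_j$ are a right and a left inverse of $L$ modulo compact operators. Indeed, the errors involve operators of order at most one whose coefficients tend to $0$ at infinity. So $L:X_{\pm\delta}\to Y_{\pm\delta}$ is Fredholm. By duality, its two indices are opposite.

\medskip

{\bf Step 2}. Let $\mathfrak D$ be the space of symmetric combinations of the functions $\zeta_jH'(s_j)$ and $\zeta_jt_jH'(s_j)$. It has dimension $2k$, and $L\mathfrak D\subset Y_\delta$. We claim that
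\begin{equation}\label{eq:dec}
w\in X_{-\delta}\ \mbox{ and }\ Lw\in Y_\delta\quad\Longrightarrow\quad w\in X_\delta\oplus\mathfrak D .
\end{equation}
Choose a smooth function $\tilde\omega$, homogeneous of degree $1$ near infinity, with $|\tilde\omega|\leq\omega$. Far out, we require that $\tilde\omega=-\omega$ in very thin cones around the rays and that $\tilde\omega=\omega$ on the support of $\zeta_0$. Let $\zeta$ be a cutoff function which, far out, vanishes near the rays and equals $1$ outside these very thin cones.

For small $\delta$ we have $L_0(\zeta w)\in e^{-\delta\tilde\omega}L^2$, and $L_0$ is invertible with this weight too. Hence $w$ has the decay of $X_\delta$ on the support of $\zeta_0$. It follows that $L_j(\zeta_jw)\in e^{-\delta t_j}L^2$.

On the orthogonal complement of $H'$, the inverse of $L_j$ is the convolution in $t_j$ with $e^{-\sqrt\ell\,|t_j|}/(2\sqrt\ell)$, which preserves this decay. The coefficient $a(t_j)$ of $H'$ satisfies $a''\in e^{-\delta t_j}L^2$, so for $t_j>0$ it is affine up to a term with the same decay. This proves (\ref{eq:dec}).

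\medskip

By (\ref{eq:dec}) and the density of $Y_\delta$ in $Y_{-\delta}$, the operators
\[
L:X_\delta\oplus\mathfrak D\to Y_\delta\qquad\mbox{and}\qquad L:X_{-\delta}\to Y_{-\delta}
\]
have the same kernel and isomorphic cokernels. The index $\iota$ of $L$ on $X_\delta$ therefore satisfies $\iota+2k=-\iota$.
\end{proof}

We also take $\delta$ so small that $\delta\omega\leq\frac12\delta_0|\x|$ near infinity.

If $\Phi(\tau,r,w)=0$, the maximum principle gives $|u_{\tau,r}+w|<1$. Together with (\ref{eq:exp}), this shows that the zeros of $\Phi(\tau,\cdot,\cdot)$ correspond exactly to the elements of $\mathcal P^{-1}(\theta)$ for the potential $F_\tau$. By Lemma~\ref{le:compact}, the set $\Phi^{-1}(0)$ is compact.

\subsection{The sine-Gordon equation}

For $\tau=0$, the function $\pi u$ solves $-\Delta(\pi u)=\sin(\pi u)$. Given $c\in\R^k$, define
\[
T_\pm(\x):=\sum_{\substack{\epsilon\in\{-1,1\}^k\\ \epsilon_1\cdots\epsilon_k=\pm1}}
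\exp\Big(\frac12\sum_{j=1}^k\epsilon_j(\x\cdot\e_j^\perp-c_j)\Big)\prod_{i<j}\Big|\tan\frac{\theta_i-\theta_j}2\Big|^{\epsilon_i\epsilon_j/2}
\]
and
\[
v_{\theta,c}:=\frac4\pi\arctan\frac{T_+}{T_-}-1 .
\]
Up to sign, this is the Hirota formula of \cite{LW}, after shifting the phases and removing a common factor from the numerator and the denominator. Replacing one pair $(\e_j,c_j)$ by $(-\e_j,-c_j)$ exchanges $T_+$ and $T_-$, and so only changes the sign of the solution. It is therefore enough to consider angles in $\mathcal A_k$.

\begin{theorem}[\cite{LW}]\label{th:LW}
For the potential $F_0$, the solutions with $2k$ ends are exactly the functions $\pm v_{\theta,c}$, with $\theta\in\mathcal A_k$ and $c\in\R^k$. Every bounded solution of $\Delta\phi-F_0''(v_{\theta,c})\phi=0$ is a linear combination of the functions $\partial_{c_j}v_{\theta,c}$.
\end{theorem}

\begin{lemma}\label{le:one}
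The map $\Phi(0,\cdot,\cdot)$ has exactly one zero, and its differential there is invertible.
\end{lemma}

\begin{proof}
Going to infinity in the direction $\pm\e_j$, the dominant terms of $T_+$ and $T_-$ are those with $\epsilon_i=\pm\operatorname{sign}(\e_j\cdot\e_i^\perp)$ for all $i\neq j$. So the ends of $v_{\theta,c}$ have directions $\pm\e_j$, and they lie on the lines $\x\cdot\e_j^\perp=c_j\mp b_j$, where $b_j$ only depends on $\theta$.

Changing $\epsilon$ into $-\epsilon$ in the sums gives
\begin{equation}\label{eq:par}
v_{\theta,c}(-\x)=(-1)^k\,v_{\theta,-c}(\x).
\end{equation}
Thus $v_{\theta,c}$ is symmetric if and only if $c=0$. Exactly one of $\pm v_{\theta,0}$ satisfies our sign convention, which proves the first assertion.

An element $(\dot r,\dot w)$ of the kernel of the differential gives a bounded symmetric solution
\[
\phi:=\sum_{j=1}^k\dot r_j\,\partial_{r_j}u_{0,r}+\dot w
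\]
of the linearized equation. By (\ref{eq:par}), the functions $\partial_{c_j}v_{\theta,c}$ have the opposite parity at $c=0$. Hence $\phi=0$ by Theorem~\ref{th:LW}. Since $\dot w$ tends to $0$ along the ends, $\dot r=0$, and then $\dot w=0$. We conclude with Lemma~\ref{le:fred}.
\end{proof}

\subsection{The degree argument}

\begin{proof}[Proof of Theorem~\ref{th:onto}]
Assume that $\Phi(1,\cdot,\cdot)$ has no zero. The map $\Phi$ is smooth and Fredholm of index $1$, hence locally proper, and its zero set is compact. So this set has a relatively open neighborhood $O$ in $[0,1]\times\R^k\times X_\delta$ such that $\Phi$ is proper on $\overline O$.

Let $f\in Y_\delta$ be small. By properness, the equation $\Phi=f$ has no solution in $\overline O\setminus O$, and none in $\overline O$ with $\tau=1$. By Lemma~\ref{le:one} and the inverse function theorem, it has exactly one solution in $O$ with $\tau=0$, and $D_{(r,w)}\Phi$ is invertible there.

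By the Sard-Smale theorem \cite{Sma}, we can choose $f$ to be a regular value. Then $\Phi^{-1}(f)\cap O$ is a compact one dimensional manifold with exactly one boundary point, which is impossible.

Hence $\Phi(1,r,w)=0$ for some $(r,w)$, and $u_{1,r}+w$ is the required solution.
\end{proof}

\end{document}
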